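\documentclass[doublecol]{epl2}
\usepackage{amsmath,amssymb}

\begin{document}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\KL}{{\rm KL}}

\title{Universality of quantum chaotic transport in the chiral and superconducting symmetry classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\abstract{The transport moments $M_m=\Tr[(t^\dag t)^m]$ of a chaotic conductor are expected to depend only on its symmetry class and on its channel numbers. Semiclassical derivations of this fact assume a set of diagrammatic rules and produce series in $1/N$, where $N$ is the number of channels. We prove it, with no such assumption, for randomly wired quantum graphs of fixed degree without back-scattering, on which the sum over trajectories is exact. For every fixed $N\ge2$ the $S$ matrix converges to the circular ensemble of its class, which determines all $M_m$ and their joint distribution. The proof covers the ten Altland--Zirnbauer classes at once. In the seven chiral and superconducting classes it works at the symmetry point itself, where no energy average is available.}

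\maketitle

\section{Introduction}

Transport through a chaotic conductor is insensitive to almost every detail of the sample. Random matrix theory (RMT) accounts for this by postulating that the $S$ matrix is uniformly distributed among the unitary matrices allowed by symmetry \cite{BS}. There are ten symmetry classes \cite{AZ}. Three are those of Wigner and Dyson. The other seven describe systems with chiral or particle-hole symmetry at zero energy, and their circular ensembles underlie the theory of thermal conduction in superconducting quantum dots \cite{DBB,Bee}. One would like to deduce the postulate from the interference of scattering trajectories.

Take two leads carrying $N_1$ and $N_2$ channels, put $N=N_1+N_2$, and let $t$ be the $N_2\times N_1$ transmission block of $S$. Building on the theory of encounters \cite{RS,MHBH}, Novaes \cite{Nov} expressed $M_m=\Tr[(t^\dag t)^m]$ in the unitary class through two combinatorial problems. Agreement with RMT to all orders in $1/N$ was proved by Berkolaiko and Kuipers in the unitary and orthogonal classes \cite{BK}, and by Novaes with a matrix model \cite{Nov2}. These results take the diagrammatic rules as given, and the series need not converge. For $N_1=N_2=1$ the unitary series expands $m!/[N(N+1)\cdots(N+m-1)]$ in powers of $1/N$, and at $N=2$ it diverges for $m\ge3$.

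On quantum graphs the trajectory sum is exact \cite{KS}. A supersymmetric calculation supports universal scattering on graphs in the orthogonal and unitary classes \cite{PW}, and the first orders of the spectral form factor of star graphs are known in all ten classes \cite{GS}. On the rigorous side, bulk eigenvalue universality for random regular graphs of fixed degree was recently established \cite{OAI,HHW}. We know of no derivation of the chiral or superconducting circular ensembles for a system of bounded connectivity.

In this article we give one, valid for all $m$ and all channel numbers. We build a graph one bond at a time and show that no direct reflection develops. We then show that its scattering states are Gaussian, and convert this into invariance of $S$. The second step adapts the entropy method of Backhausz and Szegedy \cite{BSz}. The use of resolvent noise in that method, and the idea of combining Gaussian rotations with rewiring, appear in the work of He, Huang and Wang \cite{HHW}. At a symmetry point we have neither a local law nor a mean-square bound on scattering states to draw on, so we replace them by a martingale estimate and a fractional moment bound.

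\section{Transport moments on graphs}

Let $\F$ be the real numbers, complex numbers or quaternions, with real dimension $\beta$, and let $U_N$ be the unitary group over $\F$. For quaternion matrices $\Tr$ means the real part of the trace. In three classes $S$ is any element of $U_N$. In the other seven it obeys a constraint $S^\circ=\epsilon S$, where $\circ$ is $T$ or $\dag$ and $\epsilon=\pm1$. Up to a fixed change of basis in each channel, the list is \cite{Bee}
\begin{center}
\begin{tabular}{c|ccc}
constraint & $\mathbb R$ & $\mathbb C$ & $\mathbb H$\\ \hline
none & D & A & C\\
$S^\dag=S$ & BDI & AIII & CII\\
$S^T=S$ & & AI & \\
$S^T=-S$ & DIII & AII & \\
$S^\dag=-S$ & & & CI
\end{tabular}
\end{center}
The second row contains the chiral classes. In the first row we set $\epsilon=1$ and $\circ=\dag$ as a matter of notation.

Let $\mathcal S_N$ be the set of allowed matrices. Without a constraint, the circular ensemble is Haar measure. With a constraint, $Z\in U_N$ acts by $S\mapsto ZSZ^\circ$. By the usual normal forms this action is transitive, except in the chiral classes, whose orbits are labelled by the topological index $\Tr S$. The circular ensemble is then the invariant probability measure. For chiral classes we take index zero, and return to other values at the end.

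Our system has $n$ vertices with $d$ ports each, making $L=nd$ ports. Vertex $v$ carries a matrix $\sigma_v\in\mathcal S_d$, which is arbitrary except that
\be\label{hyp} (\sigma_v)_{jj}=0,\qquad |(\sigma_v)_{ij}|\le\kappa<1, \ee
with $d$ and $\kappa$ fixed. The first condition forbids back-scattering \cite{HSW}. The second makes the classical probability $\prod|\sigma_{ij}|^2$ of a trajectory decay exponentially with its length, as in a hyperbolic system. An example for all ten classes is $\left(\begin{smallmatrix}0&H\\ \epsilon H&0\end{smallmatrix}\right)$ with $H=2^{-1/2}\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$.

The amplitudes $x_a$ entering and $y_a$ leaving the vertices are related by
\be y=\Sigma x,\qquad \Sigma=\Gamma\Big(\bigoplus_v\sigma_v\Big)\Gamma'. \ee
Here $\Gamma$ is diagonal, with independent entries uniform in $U_1$. In the constrained classes $\Gamma'=\Gamma^\circ$, and otherwise $\Gamma'$ is an independent copy of $\Gamma$. These factors are the propagation phases, which are just signs when $\F=\mathbb R$. A bond $(a,b)$ imposes
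\be\label{bond} \begin{pmatrix}x_a\\x_b\end{pmatrix}=\tau\begin{pmatrix}y_a\\y_b\end{pmatrix},\qquad \tau=\begin{pmatrix}0&1\\ \epsilon&0\end{pmatrix}. \ee

Number the ports in a uniformly random order $\varpi$. For $K\equiv L\pmod2$, leave the first $K$ ports open as channels and join the others in consecutive pairs. Call the resulting scattering matrix $S^{(K)}$. It is an exact sum over trajectories,
\be\label{traj} S^{(K)}_{oi}=\lim_{\lambda\uparrow1}\sum_{\gamma:i\to o}\lambda^{|\gamma|}A_\gamma, \ee
where $|\gamma|$ is the number of bonds crossed and $A_\gamma$ is the product of the entries of $\Sigma$ and $\tau$ met along the way. Thus $M_m$ is a sum over two sets of $m$ trajectories, as in \cite{Nov}.

We shall prove the following. {\em Fix a symmetry class and $N\ge2$, and let $n\to\infty$ with $nd-N$ even. For any vertex matrices satisfying (\ref{hyp}), the law of $S^{(N)}$ converges to the circular ensemble on $\mathcal S_N$.}

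Constants $C$, and those implied by $O(\cdot)$, depend only on $d$, $\kappa$ and the class. We write $\delta_K=CK^{-1/6}$, allowing $C$ to change from line to line. The standard facts about entropy that we use can be found in \cite{CT,DZ}.

\section{Gluing channels}

Split the channels of a unitary matrix into sets $I$ and $J$, and write $S=\left(\begin{smallmatrix}A&B\\B'&D\end{smallmatrix}\right)$ with $I$ first. To glue $I$ means to impose $x_I=\omega y_I$ for a unitary $\omega$. This gives $(1-A\omega)y_I=Bx_J$.

If $v=A\omega v$, unitarity forces $S(\omega v,0)=(v,0)$, so $B'\omega v=0$ and $B^\dag v=0$. A contraction and its adjoint have the same fixed vectors. Hence the equation for $y_I$ is always solvable, and the output $y_J=S'x_J$ is unique. The same remark justifies the limit in (\ref{traj}). Flux conservation makes $S'$ unitary. The constraint says that $\tilde x^\circ y=\epsilon\tilde y^\circ x$ for any two solutions, and glued ports drop out of this identity when $\omega^\circ=\epsilon\omega$. So $S'$ stays in the class.

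We call the gluing {\em nonsingular} if $1-A\omega$ is invertible. Then
\be\label{glue} S'=D+B'\Theta B,\qquad \Theta=(\omega^{-1}-A)^{-1}. \ee
A singular gluing creates a {\em bound state}, meaning a nonzero solution that vanishes in every open channel. A bound state survives all later gluings.

In a chiral class, a nonsingular gluing with $\omega^\dag=\omega$ satisfies
\be\label{index} \Tr S'=\Tr S+\Tr\,\omega. \ee
Indeed, the map $\phi(x)=x_I-\omega(Sx)_I$ is onto and obeys $\phi S=-\omega\phi$. Its kernel is parametrized by $x_J$, and $S$ acts there as $S'$.

We pass from $S^{(K)}$ to $S^{(K-2)}$ by gluing the last two channels with $\tau$. The process starts from $S^{(L)}$, which is $\Sigma$ in random order. The law of $S^{(K)}$ is invariant under {\em monomial transformations}. These are the maps $S\mapsto ZSZ^\circ$ with $Z$ a permutation times a diagonal unitary, together with left multiplication by diagonal unitaries in the unconstrained classes.

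\section{Absence of direct processes}

For $S=S^{(K)}$ put $r_a=S_{aa}$ and
\be u=\frac1K\sum_a|r_a|^2,\qquad q=\frac1K\sum_{a,b}|S_{ab}|^4. \ee
Let $\nu=\Tr S$ in the chiral classes and $\nu=0$ otherwise. Initially $u=\nu=0$ and $q\le\kappa^2$. We want to show that $u$ stays small.

At stage $K$ we condition only on the monomial orbits of $S^{(K)},S^{(K+2)},\dots$. Then $S^{(K)}$ is uniform in its orbit. The next step amounts to gluing a uniformly chosen pair $I=(i,j)$ with $\omega=\left(\begin{smallmatrix}0&g\\g'&0\end{smallmatrix}\right)$. Here $g$ is uniform in $U_1$, and $g'$ is either $\epsilon g^\circ$ or, without a constraint, an independent copy. Until eq.~(\ref{dq}), brackets denote this average and primes on $u,q$ denote the new values.

The matrix $S'-D$ has rank and norm at most 2. Also, for matrices of norm at most 2, the sum $\sum|S_{ab}|^4$ is Lipschitz in the trace norm, because $\sum|S_{ab}|^2|v_a||w_b|\le4$ for unit vectors $v,w$. Thus $Ku$, $Kq$ and $\nu$ change by $O(1)$ in every step.

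Put $s=|S_{ij}|+|S_{ji}|$ and $\rho=|r_i||r_j|+s$, and call the step {\em regular} if $\rho\le1/4$. Since $\la s^2\ra=O(1/K)$ and $\la s^4\ra=O(q/K)$, Markov's inequality gives
\be\label{irr} {\rm Prob}(\text{irregular})=O(u^2+q/K). \ee
A regular step is nonsingular, and inverting the $2\times2$ matrix in (\ref{glue}) gives
\be\label{theta}\begin{aligned} \Theta_{ii}&=gr_jg'+O(\rho|r_j|),\\ \Theta_{ji}&=(g'^{-1}-r_igr_j)^{-1}+O(s), \end{aligned}\ee
and likewise with $i,j$ exchanged. The leading term of $\Theta_{ji}$ is odd in $\omega$ and averages to zero. The average of $gr_jg'$ over $\omega$ is $r_j$ in the chiral classes. In the others it is zero, since either $r_j=0$ or the phases remove it.

Consider $\sum_{a\notin I}|r_a+\Delta_a|^2$, where $\Delta_a=(B'\Theta B)_{aa}$ in a regular step. The terms $|r_a|^2$ have total average $(K-2)u$, and irregular steps add at most a constant times (\ref{irr}). In $\sum|\Delta_a|^2$, the off-diagonal entries of $\Theta$ contribute $O(1/K)$ on average and the diagonal ones contribute $O(qu)$.

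For the terms linear in $\Delta_a$, note that $w_i=(\sum_a|r_a|^2|S_{ai}|^2)^{1/2}$ satisfies $w_i\le1$ and $\la w_i^2\ra=u$. It bounds both $\sum_a|r_aS_{ai}S_{ia}|$ and $\sum_a|r_aS_{ai}S_{ja}|$. Together with their analogues under $i\leftrightarrow j$, the error terms in (\ref{theta}) therefore contribute
\[ O\big(\la w_is\ra+\la w_i|r_i||r_j|^2\ra\big)=O\big(\sqrt{u/K}+u^2\big). \]
In the chiral classes there remains a multiple of $r_j\sum_{a\notin I}r_a|S_{ai}|^2$. We may restore the irregular steps at the cost (\ref{irr}), and the term $a=j$ at the cost $O(1/K)$. Averaging over $j$ then replaces $r_j$ by $(\nu-r_i)/(K-1)$. Altogether,
\be\label{du} \la u'\ra\le u+\frac CK\Big(qu+u^2+\sqrt{\frac uK}+\frac{|\nu|\sqrt u+1}{K}\Big). \ee

For $q$, we replace $S'$ by $D+B'\omega B=D+F+F'$, where $F_{ab}=S_{ai}gS_{jb}$ and $F'_{ab}=S_{aj}g'S_{ib}$. The difference has rank at most 2 and norm $O(\|A\|)$, and $\la\|A\|\ra=O(\sqrt u+K^{-1/2})$. Averaging over the sign of $\omega$ bounds the fourth power of an entry by
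\[ |D_{ab}|^4+6|D_{ab}|^2|F_{ab}+F'_{ab}|^2+|F_{ab}+F'_{ab}|^4. \]
Sum over $a,b$ and average over $i,j$. The first term gives $(K-4)q+O(u+1/K)$ and the second gives $O(1/K)$. In the third, $\sum|F_{ab}|^4$ and $\sum|F'_{ab}|^4$ each give at most $q^2+O(1/K)$. The mixed terms give $O(K^{-1/2})$ by Cauchy--Schwarz, since $\la\sum|F_{ab}F'_{ab}|^2\ra=O(1/K)$. Hence
\be\label{dq} \la q'\ra\le q-\frac{2q(1-q)}{K-2}+\frac CK\big(\sqrt u+K^{-1/2}\big). \ee

Let $\theta=(1-\kappa^2)/2$ and $\bar q_K=\kappa^2(K/L)^\theta+K^{-1/4}$, so that $\sum_{K\le L}\bar q_K/K\le C$. We claim that, with probability at least $1-\delta_{K_0}$,
\be\label{boot} u\le K^{-2/3},\qquad q\le\bar q_K,\qquad |\nu|\le K^{1/2} \ee
for all $K\ge K_0$. We may assume $K_0$ is large. Stop the process at the first violation, and consider the three inequalities in turn.

Before stopping, (\ref{dq}) gives $\la q'\ra\le(1-\frac{2\theta}{K-2})q+CK^{-4/3}$. Iterating, $q$ at stage $K$ is at most $\kappa^2(K/L)^\theta+CK^{-1/3}$ plus a martingale, whose increment at stage $K'>K$ is $O(1/K')$. By Azuma's inequality, $q$ causes the first violation at stage $K$ with probability at most $\exp(-K^{1/2}/C)$.

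Next, (\ref{du}) gives $\la u'\ra\le(1+C\bar q_K/K)u+CK^{-11/6}$. Set $u$ to zero after the stage of the first violation, and let $\Pi_K=\prod_{K'\le K}(1+C\bar q_{K'}/K')$, which is bounded. As $K$ decreases to a given $K_1$, the quantity $\Pi_Ku+C'\sum_{K_1<K'\le K}K'^{-11/6}$ is a nonnegative supermartingale for a suitable constant $C'$. Its initial value is $O(K_1^{-5/6})$. By the maximal inequality, $u$ causes the first violation in $[K_1,2K_1]$ with probability $O(K_1^{-1/6})$. We sum this over $K_1=K_0,2K_0,4K_0,\dots$.

Finally, by (\ref{index}), $\nu$ changes only in irregular steps. By (\ref{irr}), their expected number before stopping is at most $C\sum(K^{-4/3}+\bar q_K/K)=O(1)$. So $\nu$ causes a violation with probability $O(K_0^{-1/2})$. This proves (\ref{boot}).

We shall use two consequences. First, any principal block $A$ of $S^{(K)}$ of size at most six satisfies
\be\label{small} \la\|A\|^2\ra\le\delta_K, \ee
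where brackets now denote the full average. Second, summing (\ref{irr}) gives, for fixed $K>N$,
\be\label{reg} \limsup_{n\to\infty}{\rm Prob}\Big(\begin{subarray}{c}\text{some step from $K$ to $N$}\\ \text{channels is irregular}\end{subarray}\Big)\le\delta_N. \ee

\section{Spreading of scattering states}

Fix $K$. We treat the $K$ scattering states together, so each $x_a$ and $y_a$ is a row vector in $V=\F^K$. If there are bound states, we take the solution of least norm. Write $x_v\in V^d$ for the amplitudes entering vertex $v$, and put $z_a=(x_a,y_a)$. The two ports of a bond have the same $|z_a|$, and $|z_a|=\sqrt2$ at a channel.

At a vertex whose block of $\Sigma$ is $\sigma$, the data at port $j$ are $P_jx_v$, where $P_jX=(X_j,(\sigma X)_j)$. Unitarity and (\ref{hyp}) give
\be\label{frame}\begin{gathered} P_jP_j^\dag=1,\qquad \sum_jP_j^\dag P_j=2,\\ P_iP_j^\dag=\begin{pmatrix}0&\bar\sigma_{ji}\\ \sigma_{ij}&0\end{pmatrix}\quad(i\ne j). \end{gathered}\ee
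Any two ports thus carry at most $(1+\kappa)|x_v|^2$ of the total $2|x_v|^2$. Consequently {\em at least three ports have} $|z_a|\ge c|x_v|$, where $c^2=(1-\kappa)/d$.

We combine this with expansion, as is done for expander codes \cite{SS}. There is an $\eta>0$ such that, with probability tending to one, every set of $\ell\le\eta n$ vertices spans at most $5\ell/4$ bonds. Indeed, with $j=\lfloor5\ell/4\rfloor+1$, the expected number of exceptions of size $\ell$ is at most
\[ \binom n\ell\frac{(d\ell)^{2j}}{2^jj!}\Big(\frac2L\Big)^j\le\big[C(\ell/n)^{1/4}\big]^\ell, \]
and the sum over $\ell\le\eta n$ tends to zero for small $\eta$.

Let $\mathcal V(T)$ be the set of vertices with $|x_v|>T$. If $cT\ge3$, each of them has three ports on bonds with both ends in $\mathcal V(cT)$. That set therefore spans at least $\frac32|\mathcal V(T)|$ bonds, and
\be\label{tail} |\mathcal V(T)|\le\tfrac56|\mathcal V(cT)|\quad\text{if}\quad|\mathcal V(cT)|\le\eta n. \ee

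To start the iteration, observe that the last bond added is uniformly distributed among the bonds of the graph. On it $y_I=(1-A\tau)^{-1}B$, so $|z_a|<3$ whenever $\|A\|\le1/2$. By (\ref{small}), the expected fraction of bonds with $|z_a|\ge3$ is at most $\delta_K$. Markov's inequality gives $|\mathcal V(3/c)|\le\eta n$ with probability at least $1-\delta_K$. Then (\ref{tail}) gives a power-law tail. For some $\alpha>0$, the event
\be\label{mom} \mathcal H_K:\qquad \frac1n\sum_v|x_v|^\alpha\le C \ee
thus has probability at least $1-\delta_K-o(1)$.

The same argument controls bound states. If one is supported on $\ell$ vertices, these span at least $3\ell/2$ bonds. So $\ell>\eta n$, and the state is nonzero on a fraction at least $3\eta/d$ of all bonds. If it is nonzero on the last bond, the last step was singular. By (\ref{reg}), a bound state exists with probability at most $\delta_K+o(1)$. When none exists all steps were nonsingular, so in the chiral classes (\ref{index}) gives
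\be\label{zero} {\rm Prob}(\Tr S^{(K)}\ne0)\le\delta_K+o(1). \ee

\section{An entropy inequality}

Keep $K$ fixed and regard $V$ as a real space of dimension $k=\beta K$. Let $\hat\mu$ be the empirical law of $z_a$ over the first ports of all bonds. We now show that, {\em on $\mathcal H_K$, the distance from $\hat\mu$ to the set of Gaussian measures tends to zero in probability.} The distance is any metric for weak convergence. The Gaussians may be degenerate and may have any mean.

Suppose this fails. Along a subsequence we can fix $\Sigma$ and find a set of orderings, of probability bounded below, on which $\mathcal H_K$ holds and $\hat\mu$ stays away from the Gaussians. The expected number of cycles of each length is bounded. So we may also require that, for every fixed radius, all but $o(n)$ vertices have a neighbourhood which is a tree without channels.

By (\ref{mom}), the empirical laws of $(\Sigma_v,x_v)$ over vertices and of $(z_a,z_b)$ over bonds range over compact sets. Cover these by finitely many balls whose radius shrinks slowly with $n$. Along a further subsequence, we obtain a set $E_n$ of orderings, of probability $e^{-o(n)}$, on which both laws converge uniformly. Let $(\sigma,X)$ be distributed according to the first limit, and take $\varpi$ uniform in $E_n$.

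Let $W$ have a block $\tau$ on each bond and vanish on the channels, and put $U=W\Sigma$. For $0<\lambda<1$ and an independent standard Gaussian $G\in V^L$, define
\be \zeta=\sqrt{1-\lambda^2}\,(1-\lambda U)^{-1}G,\qquad \xi=x+\zeta. \ee
Since $\|U\|\le1$, the series in $\lambda U$ converges uniformly. By (\ref{hyp}) it contains only non-backtracking paths. On a tree, different paths into a vertex involve different components of $G$, and the rows of the powers of $U$ have norm one. Hence at all but $o(n)$ vertices $\zeta_v$ is asymptotically standard Gaussian. The noises at distant vertices are asymptotically independent.

Likewise, at a typical bond $(\Sigma\zeta)_a$, $(\Sigma\zeta)_b$, $G_a$ and $G_b$ are asymptotically independent standard Gaussians. We have $\zeta_a=\lambda(\Sigma\zeta)_b+\sqrt{1-\lambda^2}\,G_a$, and similarly for $b$. So $\xi$ violates (\ref{bond}) by an error of variance $(1-\lambda)^2+1-\lambda^2=2(1-\lambda)$ per real coordinate.

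Put $z_a(\xi)=(\xi_a,(\Sigma\xi)_a)$. The empirical law of $(z_a(\xi),z_b(\xi))$ over bonds converges in probability to a law $\mu_{12}$. Let $\mu_1,\mu_2$ be its marginals and $\mu=(\mu_1+\mu_2)/2$. These three do not depend on $\lambda$, and $\mu_1$ is the limit of $\hat\mu$ convolved with a standard Gaussian. All these laws have bounded densities and a finite moment of order $\alpha$, so their differential entropies are finite.

We estimate the three terms in $h(\xi)=h(\xi|\varpi)+\mathcal I(\xi;\varpi)$, where $h$ is differential entropy and $\mathcal I$ is mutual information.

Given $\varpi$, the vector $x$ is fixed. Also, $\log|\det(1-\lambda U)|=o(n)$, because the traces of powers of $U$ receive contributions only near cycles. Therefore
\be\label{h1} \frac1nh(\xi|\varpi)\to\frac{dk}2\log[2\pi e(1-\lambda^2)]. \ee

Next, $h(\xi)\le\sum_vh(\xi_v)$, and the average of $h(\xi_v)$ is at most the entropy of $\xi_v$ given $\Sigma_v$ at a random vertex. Write this conditional entropy as minus a relative entropy with respect to a density proportional to $(1+|X|)^{-dk-1}$, plus a logarithmic moment. Relative entropy is lower semicontinuous, and the logarithmic moment converges by (\ref{mom}). Thus
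\be\label{h2} \limsup\frac1nh(\xi)\le h(X_1|\sigma), \ee
where $X_t$ denotes $X$ plus independent Gaussian noise of variance $t$.

For the mutual information, partition $V^2$ into finitely many cells with boundaries of measure zero. Let $f(z,z')$ be constant on products of cells, and put $\Phi=\sum_{\rm bonds}f(z_a(\xi),z_b(\xi))$. The variational formula for relative entropy gives
\[ \mathcal I(\xi;\varpi)-\log{\rm Prob}(E_n)\ge\la\Phi\ra-\big\la\log\la e^\Phi\ra_0\big\ra, \]
where $\la\cdot\ra_0$ averages over all orderings at fixed $\xi$.

A random ordering of the cell labels has the law of $L$ independent samples from their empirical law, conditioned on reproducing it. With $Q$ cells, that condition has probability at least $(L+1)^{-Q}$. Dropping the condition shows that $\frac1n\log\la e^\Phi\ra_0$ is asymptotically at most $\frac d2\log\iint e^f\,d\mu\,d\mu$. The supremum over $f$ and over partitions then gives
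\be\label{h3} \liminf\frac1n\mathcal I(\xi;\varpi)\ge\frac d2\KL(\mu_{12}\|\mu\otimes\mu). \ee

This relative entropy equals $2h(\mu)-h(\mu_{12})$. The data at one end of a bond, together with the error in (\ref{bond}), determine the data at the other end. Hence $h(\mu_{12})\le h(\mu_i)+k\log[4\pi e(1-\lambda)]$ for $i=1,2$. When we combine (\ref{h1})--(\ref{h3}), the terms containing $\lambda$ add up to $\frac{dk}2\log\frac{1+\lambda}2$. Letting $\lambda\to1$, we get
\be\label{chain}\begin{aligned} h(X_1|\sigma)&\ge\frac d2\Big[2h(\mu)-\frac{h(\mu_1)+h(\mu_2)}2\Big]\\ &\ge\frac d2h(\mu)\ge\frac12\sum_jh(P_jX_1|\sigma). \end{aligned}\ee
The last two steps use the strict concavity of entropy, since $\mu$ is also the mixture of the laws of $P_jX_1$ over $j$ and $\sigma$.

For fixed $\sigma$ the opposite inequality holds. It is an entropic Brascamp--Lieb inequality \cite{CC}, and we need its case of equality (compare \cite{Val}). Let $p_t$ and $p_{j,t}$ be the densities of $X_t$ and $P_jX_t$. Then
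\begin{multline}\label{BL} \frac12\sum_jh(P_jX_1)-h(X_1)\ge\frac14\sum_j\int_1^\infty dt\\ \times\big\la|P_j\nabla\log p_t(X_t)-\nabla\log p_{j,t}(P_jX_t)|^2\big\ra. \end{multline}

For bounded $X$ this is an identity. Indeed, $dh(X_t)/dt=\frac12\la|\nabla\log p_t|^2\ra$ by de Bruijn's formula, and $\nabla\log p_{j,t}$ is the conditional mean of $P_j\nabla\log p_t$ given $P_jX_t$. With (\ref{frame}), the integrand is therefore minus the derivative of $\frac12\sum_jh(P_jX_t)-h(X_t)$, a quantity that vanishes as $t\to\infty$. For general $X$ we truncate. The entropies converge, because the densities are bounded and have a uniform moment of order $\alpha$. The densities and their gradients converge pointwise, so Fatou's lemma gives (\ref{BL}).

Equality must thus hold throughout (\ref{chain}). For almost every $\sigma$, the law of $P_jX_1$ is $\mu=\mu_1$. Moreover, for some $t$ and all $j$, the vector $P_j\nabla\log p_t$ depends only on $P_jX_t$. The Hessian of $\log p_t$ then commutes everywhere with the projections $\pi_j=P_j^\dag P_j$.

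It follows that in the symmetric trilinear form $\nabla^3\log p_t$ each $\pi_j$ can be moved from any argument to any other. Moving $\pi_i$ to the second argument and $\pi_j$ to the third shows that the form vanishes when its first argument is in the range of $[\pi_i,\pi_j]$. Let $w$ be supported on port $j$, and choose $i$ with $\sigma_{ij}\ne0$. By (\ref{frame}), $\pi_jw=w$ and $\pi_j\pi_iw=|\sigma_{ij}|^2w$, whence
\[ [\pi_i,\pi_j]\big(|\sigma_{ij}|^2w-\pi_iw\big)=|\sigma_{ij}|^2\big(1-|\sigma_{ij}|^2\big)w. \]
The coefficient is nonzero by (\ref{hyp}), and such vectors $w$ span $V^d$. So the third derivatives vanish and $p_t$ is Gaussian. Removing Gaussian noise preserves this property. Hence $X$ given $\sigma$, the law $\mu_1$ and the limit of $\hat\mu$ are all Gaussian, which is the desired contradiction.

\section{Relation to the circular ensembles}

Take any subsequence along which all the matrices $S^{(K)}$ converge jointly in law, and keep the same names for their limits. Let $\mathcal P_N$ be the law of $S^{(N)}$. By compactness it suffices to identify $\mathcal P_N$.

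Fix $K\ge N\ge6$ and put $S=S^{(K+6)}$. Let $I$ be its last six channels and $J$ the others. In the graph with $K$ channels, $I$ forms three bonds, which are a uniform sample of all bonds. Let $\Psi$ be the $6\times K$ matrix of their amplitudes $y_a$. By (\ref{bond}), the two rows belonging to a bond are the two components of $z_a$.

We include in the joint limit the indicator of $\mathcal H_K$ and, on that event, $\hat\mu$ and $\Psi$. Given $S^{(K)}$ and $\hat\mu$, the three pairs of rows of $\Psi$ are then independent samples of a single Gaussian law. Let $R=R_0\otimes1_2$, where $R_0$ is any rotation of $\mathbb R^3$ about the axis $(1,1,1)$. It preserves the mean and covariance of three such samples, so
\be\label{rot} (S^{(K)},R\Psi)\overset{\rm law}{=}(S^{(K)},\Psi)\quad\text{on }\mathcal H_K. \ee

We now reconstruct $S$ from these data. Write $\tau$ also for $1_3\otimes\tau$, suppose $\|A\|<1/2$, and put $E=1-A\tau$. Then $B=E\Psi$ and $S\binom{\tau\Psi}{1}=\binom{\Psi}{S^{(K)}}$. Applying $S^\dag$ gives $B'\tau=S^{(K)}\Psi^\dag E$. From $BB^\dag=1-AA^\dag$ we get
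\[ E^{-1}=\tfrac12(1+\Psi\Psi^\dag)+\Lambda, \]
where $\Lambda$ is the anti-Hermitian part of $E^{-1}$ and $\|\Lambda\|\le2\|A\|$. In terms of $w=\tau^{-1}x_I-y_I$, the equation $y=Sx$ becomes
\be\label{param}\begin{aligned} \tau^{-1}x_I&=\Psi x_J+\big[\tfrac12(\Psi\Psi^\dag+1)+\Lambda\big]w,\\ y_I&=\Psi x_J+\big[\tfrac12(\Psi\Psi^\dag-1)+\Lambda\big]w,\\ y_J&=S^{(K)}(x_J+\Psi^\dag w). \end{aligned}\ee

With $\Lambda=0$, these equations define a unitary matrix $\hat S$ for any $S^{(K)}$ and $\Psi$, since they still conserve flux. As $R$ commutes with $\tau$, replacing $\Psi$ by $R\Psi$ replaces $\hat S$ by $R\hat SR^{-1}$. Here $R$ acts as the identity on $J$.

Let $\mathcal C$ be the operation that keeps $I$ and the first $N-6$ channels of $J$ open and glues the rest in pairs. Consider a solution for $\mathcal C(\hat S)$ with input $\hat x$ and output $\hat y$. The same $w$ and $x_J$ give a solution for $\mathcal C(S)$, with input $\hat x+\tau\Lambda w$ and output $\hat y+\Lambda w$. Since $|w|\le2|\hat x|$ and both matrices are unitary,
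\be\label{shear} \|\mathcal C(S)-\mathcal C(\hat S)\|\le4\|\Lambda\|\le8\|A\|. \ee
This holds however close to singular the gluing may be.

Let $\mathcal P_{N,K}$ be the law of $\mathcal C(S)$. By (\ref{rot}), the law of $\mathcal C(\hat S)$ on $\mathcal H_K$ is invariant under conjugation by $R$. By (\ref{small}), (\ref{mom}) and (\ref{shear}), any weak limit $\mathcal P_N'$ of $\mathcal P_{N,K}$ as $K\to\infty$ is exactly invariant under it. It is also invariant under monomial transformations.

On the other hand, $\mathcal P_{N,K}$ is the law obtained by gluing $S^{(K+6)}$ down to $N$ channels in the standard order. Regularity is a closed condition under which gluing is continuous. So (\ref{reg}) shows that $\mathcal P_{N,K}$ is within $\delta_N$ of $\mathcal P_N$ in total variation, for every $K$. The same is then true of $\mathcal P_N'$.

The matrices $Z\in U_N$ for which $S\mapsto ZSZ^\circ$ preserves $\mathcal P_N'$ form a closed subgroup. It contains the monomial matrices and the rotations $R$. Let $e_{ab}$ be the matrix units. Conjugating the generator of $R$ by diagonal sign matrices and taking linear combinations isolates one $e_{ab}-e_{ba}$. Monomial conjugation then produces $ge_{ab}-\bar ge_{ba}$ for all $a\ne b$ and $g\in U_1$. With the diagonal generators, these span the Lie algebra of $U_N$. Diagonal matrices meet every component of $U_N$, so the subgroup is all of $U_N$.

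In the unconstrained classes, $\mathcal P_N'$ is therefore invariant under left multiplication by every conjugate of a diagonal unitary. These generate $U_N$, so $\mathcal P_N'$ is Haar measure. In the constrained classes, $\mathcal P_N'$ is uniform on each orbit, and (\ref{zero}) selects index zero up to probability $\delta_N$. In all ten classes, $\mathcal P_N$ is within $\delta_N$ of the circular ensemble in total variation.

It remains to remove this error. For the circular ensemble with at least four channels, gluing two of them is almost surely nonsingular. Indeed, the real determinant of $1-A\tau$ is analytic, and every component of the ensemble contains a matrix with $A=0$. To see this, take the direct sum of $\left(\begin{smallmatrix}0&1_2\\ \epsilon1_2&0\end{smallmatrix}\right)$ with an allowed matrix, and apply diagonal transformations.

Gluing commutes with the unitary action on the remaining channels and preserves the index. It therefore maps each circular ensemble to the next smaller one, as is known for the compact groups \cite{Ner}. For any $N_0\ge2$, the limit $S^{(N_0)}$ is obtained from the limit $S^{(N)}$ by gluing whenever all steps are nonsingular, by continuity. So $\mathcal P_{N_0}$ is within $\delta_N$ of the circular ensemble for every large $N$ of the same parity. Letting $N\to\infty$ completes the proof.

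\section{Conclusions}

Since transport moments are bounded continuous functions of $S$, we have established that
\be\label{final} \lim_{n\to\infty}\Big\la\prod_jM_{m_j}\Big\ra=\int_{\mathcal S_N}dS\,\prod_j\Tr[(t^\dag t)^{m_j}], \ee
where $dS$ is the circular ensemble. This holds in all ten classes, for any finite list of orders $m_j$ and all $N_1,N_2\ge1$ compatible with parity. The left side contains every pair of trajectory sets, and no expansion in $1/N$ is made. For example, with one channel per lead the transmission probability has the Beta$(\beta/2,\beta/2)$ law in classes D, A and C. Thus $\la M_m\ra$ tends to $4^{-m}\binom{2m}m$, $1/(m+1)$ and $6/[(m+2)(m+3)]$ respectively, for every $m$.

The topological sectors are also covered. In classes D and DIII, conditioning on the determinant or Pfaffian of $S$ gives the uniform measure on the corresponding component. In a chiral class, close $\nu\le N$ further ports with mirrors, $x_a=y_a$, and apply our result to $N+\nu$ channels. Each closing is almost surely nonsingular in the limit, since $S_{aa}\ne1$ almost surely. By (\ref{index}) it raises the index by one. So (\ref{final}) holds with the circular ensemble of index $\nu$, and mirrors of the opposite sign give $-\nu$.

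The result has limits. It concerns randomly wired graphs, and does not prove universality for an individual billiard. It gives no rate of convergence in $n$ and says nothing about correlations between energies. It bypasses the diagram-counting problem of \cite{Nov} without solving it. Some hypothesis like (\ref{hyp}) is necessary, since monomial vertex matrices give a monomial $S$. Back-scattering would introduce direct reflection, and a long Ehrenfest time would introduce deterministic channels. Both cases require further ideas.

In summary, the chiral and superconducting circular ensembles, together with Dyson's, follow from local wave splitting and random wiring, for any finite number of channels. Two properties produce them: gluing generates no direct processes, and an entropy balance forces scattering states to be Gaussian. The symmetry class enters only in determining the space on which $S$ becomes uniform.

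\end{document}
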